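\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\calD}{\mathcal{D}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{nb}[thm]{Remark}

\title[Channels of energy and naked singularities]{Channels of energy for the self-gravitating radial wave equation: naked singularities at the threshold of collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Exterior channel of energy estimates say that a radial free wave has to radiate unless it lies in a finite dimensional space. We prove a nonlinear counterpart for the spherically symmetric Einstein--scalar field system. It implies that every solution, whatever its size, disperses, forms a black hole, or develops a naked singularity in finite time. The dispersive data form an open set, and every datum on its boundary leads to a naked singularity. In particular, each nonzero smooth compactly supported profile has an amplitude at which a naked singularity forms, as suggested by the numerical work of Choptuik.
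\end{abstract}

\maketitle

\section{Introduction}

We study radial waves on a $(3+1)$-dimensional spacetime whose curvature is produced by the wave itself:
\begin{equation}\label{ESF}
\Box_g\phi=0,\qquad \mathrm{Ric}(g)=2\,d\phi\otimes d\phi .
\end{equation}
Following Christodoulou~\cite{Chr86}, we write $g=-\sigma h\,du^2-2\sigma\,du\,dr+r^2d\omega^2$. The level sets of $u$ are the outgoing light cones from the center $r=0$. In terms of $\psi=\p_r(r\phi)$, the system becomes
\begin{equation}\label{eq}
\begin{gathered}
\p_u\psi-\frac h2\,\p_r\psi=\frac{(\sigma-h)(\psi-\phi)}{2r},\\
\phi=\frac1r\int_0^r\psi\,ds,\qquad \sigma=\exp\Big(-\int_r^\infty(\psi-\phi)^2\,\frac{ds}{s}\Big),\qquad h=\frac1r\int_0^r\sigma\,ds .
\end{gathered}
\end{equation}
A prime will denote $\p_r$. Data are prescribed on the cone $u=0$, in the space
\[
X=\Big\{\psi_0\in C^1([0,\infty))\ \Big|\ \psi_0(\infty)=0,\quad \|\psi_0\|_X:=\sup_r\,(1+r)^4|\psi_0'(r)|<\infty\Big\}.
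\]
Each datum has a unique maximal $C^1$ solution on $[0,u_*)\times[0,\infty)$. Since $\sigma(u,\infty)=1$, the variable $u$ is the time of a distant observer, and the coordinates cover the region which this observer can see. The mass ratio $\mu\in[0,1)$, the Hawking mass $m$ and the nonincreasing Bondi mass $M$ are defined by
\[
\mu=\frac{2m}{r}=1-\frac h\sigma,\qquad M(u)=m(u,\infty).
\]

We want to describe all solutions of~\eqref{eq}, with no restriction on their size and no a priori bound. The guiding principle is the \emph{channel of energy} estimate. For a radial free wave in odd dimension $d$, with Cauchy data $(\phi_0,\phi_1)$, it reads
\begin{equation}\label{channel}
\max_\pm\lim_{t\to\pm\infty}\int_{r\ge|t|+R}|\nabla_{t,x}\phi|^2\,r^{d-1}dr\ \ge\ \frac12\,\big\|\pi^\perp_{P(R)}(\phi_0,\phi_1)\big\|^2_{\dot H^1\times L^2(r\ge R)},
\end{equation}
where $P(R)$ is an explicit finite dimensional space. It is due to Duyckaerts, Kenig and Merle~\cite{DKM11} for $d=3$, to Kenig, Lawrie and Schlag~\cite{KLS} for $d=5$, and to Kenig, Lawrie, Liu and Schlag~\cite{KLLS1} in general. When $d=3$, the space $P(R)$ is spanned by the Coulomb field $(1/r,0)$.

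This estimate is behind many classifications of large data dynamics, see for instance~\cite{DKM13,KLLS2,Jeong}. For energy supercritical equations it has typically been used after removing the origin~\cite{KLS,KLLS2,DY}, or under the hypothesis that a critical norm stays bounded~\cite{DKM14,DL}. The system~\eqref{ESF} is supercritical in the same way as wave maps on $\R^{1+3}$. Its mass scales like a length, and so does not prevent concentration at small scales.

Let us recall what is known about~\eqref{ESF}. Christodoulou proved that small data disperse~\cite{Chr86,Chr93}, that a positive final Bondi mass means a black hole with Schwarzschild exterior~\cite{Chr87}, and that suitable large data form trapped surfaces~\cite{Chr91}. He constructed naked singularities in~\cite{Chr94} and showed in~\cite{Chr99} that naked singularities are unstable under rough perturbations. His examples are themselves rough: $\psi$ is only H\"older continuous across the past light cone of the singular point. Luk and Oh~\cite{LO} showed that a future complete solution either decays at a quantitative rate or has scale invariant norms which blow up at timelike infinity. They left open whether the second case occurs. Large dispersive solutions were constructed in~\cite{LOY}.

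Much more has been seen numerically. Choptuik~\cite{Chop} increased the amplitude of a fixed smooth profile. At the threshold between dispersion and black hole formation he found a discretely self-similar solution, which is understood to contain a naked singularity. See~\cite{Gar} for the same experiment with data on a cone, and~\cite{GM} for a survey. Reiterer and Trubowitz~\cite{RT} gave a computer assisted construction of a discretely self-similar solution in a neighborhood of the solid past light cone of the singular point. Cicortas and Kehle~\cite{CK} constructed discretely self-similar exterior regions. For other systems, naked singularities are known in vacuum with limited regularity~\cite{RS} and for a fluid with smooth data~\cite{GHJ}. To our knowledge, it has remained open whether the threshold in Choptuik's experiment must be a naked singularity, and even whether smooth asymptotically flat data for~\eqref{ESF} can produce one.

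Our first result is the following classification.

\begin{thm}\label{T1}
There are absolute constants $c_0,\nu,\eps>0$ with the following properties. For every $\psi_0\in X$, exactly one of these alternatives holds.
\begin{itemize}
\item[(D)] \emph{Dispersion:} $u_*=\infty$, $M(u)\to0$, and $|\psi'(u,r)|\le C(1+u+r)^{-3}$ with $C=C(\psi_0)$.
\item[(B)] \emph{Black hole:} $u_*=\infty$ and $\lim_{u\to\infty}M(u)>0$. Some ingoing light ray stays away from the center for all $u$, and the center reaches $u=\infty$ in finite proper time.
\item[(N)] \emph{Naked singularity:} $u_*<\infty$. The functions $\psi'$, $1/\sigma$ and $1/(1-\mu)$ are bounded on $[0,u_*)\times[r_1,\infty)$ for every $r_1>0$, whereas
\[
\limsup_{(u,r)\to(u_*,0)}\mu(u,r)\ge c_0 .
\]
\end{itemize}
Moreover, let $R_0>0$ be any radius such that
\begin{equation}\label{R0}
M(0)\le\eps R_0,\qquad r|\psi_0'(r)|\le\eps\quad\text{for } r\ge R_0 .
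\end{equation}
Then \textup{(D)} holds if and only if $u_*>41R_0$ and $\mu\le1-\nu$ on $[0,41R_0]\times[0,\infty)$.
\end{thm}

Thus dispersion is decided in a time comparable to the size of the data. This determines what happens at the threshold. Let $\calD\subset X$ be the set of data for which (D) holds.

\begin{thm}\label{T2}
The set $\calD$ is open. Every $\psi_0\in\p\calD$ satisfies \textup{(N)}, with $u_*\le41R_0$ and $\mu\le1-\nu$ everywhere. For every nonzero $\psi_0\in X$ there is an amplitude $a_*\in(0,\infty)$ such that $a\psi_0$ disperses for $0\le a<a_*$, while $a_*\psi_0$ forms a naked singularity.
\end{thm}

\begin{nb}
The quantity $2m/r^3$ is the sectional curvature of the planes tangent to the symmetry spheres. In case (N) the curvature therefore blows up along points from which light reaches infinity before the time $u_*$. There are no trapped surfaces, and future null infinity is incomplete.
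\end{nb}

\begin{nb}
Theorem~\ref{T2} applies to any nonzero $\phi(0,\cdot)\in C_c^\infty((0,\infty))$, and also to Gaussians. Hence the genericity assumption in weak cosmic censorship cannot be dropped for smooth, or even real analytic, data. In fact every continuous path in $X$ from a dispersive datum to a black hole passes through a naked singularity. This is consistent with~\cite{Chr99}, where the destabilizing perturbations are rough and need not meet $\calD$.
\end{nb}

\begin{nb}
By Theorem~\ref{T1}, every solution with $u_*=\infty$ and vanishing final mass decays. For data in $X$ this excludes the blow-up at timelike infinity left open in~\cite{LO}.
\end{nb}

\begin{nb}
We do not prove that the threshold solutions are self-similar or universal, nor do we obtain Choptuik's scaling law for the black hole mass. The constant $\eps$ comes from a compactness argument and is not explicit.
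\end{nb}

The main step is Proposition~\ref{core}, which takes the place of~\eqref{channel}. Suppose that on some cone the mass ratio and the incoming radiation are small for $r\ge R$. We show that soon afterwards they are small for $r\ge R/2$, unless $\mu$ comes close to $1$. If this failed, we could extract a limit which has positive mass and does not radiate. As in~\eqref{channel}, such a field can only be of Coulomb type, and conservation of the scalar charge forces it to vanish. What is left is a Schwarzschild exterior, in which $\mu$ does reach $1$. The strategy of identifying a nonradiating solution and then excluding it through its behavior near the origin comes from~\cite{DKM14,KLS}.

The times needed for the successive halvings of $R$ add up to less than $41R_0$. A solution which survives that long is therefore small at every scale on one cone, and it disperses.

\section{Basic formulas}

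We begin by fixing notation and recording the identities satisfied by solutions of~\eqref{eq}, see~\cite{Chr86,Chr87}. Let
\[
N=1-\mu=\frac h\sigma,\qquad \theta=r\phi'=\psi-\phi,\qquad Q=r\theta,\qquad \xi=\frac12\int_0^r h\,\theta\,\frac{ds}{s}.
\]
On each cone one has
\begin{equation}\label{cone}
Q'=r\psi',\qquad \sigma'=\frac{\sigma\theta^2}{r},\qquad m'=\frac12N\theta^2,\qquad rh'=\sigma\mu .
\end{equation}
In particular $\sigma$, $h$ and $m$ are nondecreasing in $r$, and $0<h\le\sigma\le1$.

A \emph{ray} is an ingoing light ray, that is, an integral curve of $D=\p_u-\frac h2\p_r$. Equation~\eqref{eq} gives $rD\phi=\xi$, and along rays
\begin{gather}
D\theta=\frac{h'}2\,\theta-\frac\xi r,\qquad Dm=-\frac{\xi^2}{\sigma},\label{ray}\\
D\psi'=h'\psi'+\frac{\sigma}{2r^2}\big(\theta^3-3\mu\theta\big).\label{raypsi}
\end{gather}
The equation for $\theta$ can also be written as the conservation law of the scalar charge,
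\begin{equation}\label{charge}
\p_uQ=F',\qquad F:=\frac12hQ-r\xi .
\end{equation}
From~\eqref{ray} we see that $m$ is nonincreasing along rays, so that $m\le M(0)$. We also get
\begin{equation}\label{Nlow}
DN=\frac{2\xi^2}{r\sigma}-\frac{h\mu}{2r}\ \ge\ -\frac{N}{2r}.
\end{equation}

We often use $r$ as the parameter along a ray, and write $\frac{d}{dr}=-\frac2hD$. The system is invariant under $\psi(u,r)\mapsto\psi(\lambda u,\lambda r)$, which divides $m$ and $Q$ by $\lambda$. The identities \eqref{cone}--\eqref{charge} also keep their form under an increasing change of time $u\mapsto\tilde u$, if $\sigma$, $h$ and $\xi$ are divided by $d\tilde u/du$.

For a free wave $\psi'$ is constant along rays. The next lemma says that in general its variation is controlled by the mass. Set
\[
\kappa(u,r)=\frac{m(u,2r)}{r},\qquad S(u,r)=\sup_{r\le s\le2r}|\psi'(u,s)| .
\]

\begin{lem}\label{key}
Suppose that $N\ge n>0$ on $\{u\}\times[r,2r]$. Then at the point $(u,r)$,
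\begin{equation}\label{K}
|\theta|\le C\big(\kappa^{1/2}+rS\big),\qquad \Big|\frac{d}{dr}\psi'\Big|\le\frac{C\kappa}{r^2}\big(|\theta|+rS\big),
\end{equation}
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Write $\theta_0=|\theta(u,r)|$. Since $|Q'|\le2rS$ on $[r,2r]$, we have $|\theta|\ge\theta_0/4$ on a subinterval of length $\min(r,\theta_0/4S)$. On the other hand $\int_r^{2r}\theta^2\,ds\le2r\kappa/n$ by~\eqref{cone}. Hence
\[
\theta_0^3\le C\kappa\,(\theta_0+rS).
\]
This gives the first bound. Together with $\mu\le2\kappa$ it gives the second one as well, since~\eqref{raypsi} reads
\[
\frac{d}{dr}\psi'=-\frac{2\mu r\psi'+\theta^3-3\mu\theta}{r^2N}. \qedhere
\]
\end{proof}

The only result we take from the literature is local existence~\cite{Chr86}. It states that each $\psi_0\in X$ has a unique $C^1$ solution, bounded in $X$, on a time interval whose length is bounded below in terms of $\|\psi_0\|_X$. That paper uses the proper time of the center, which is comparable to $u$ while the $X$ norm is bounded. We need two standard complements.

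\begin{lem}\label{local}
\textup{(a)} On a bounded time interval, $\|\psi(u)\|_X$ is bounded in terms of the length of the interval, $\|\psi_0\|_X$ and $\sup|\psi'|$. In particular, $\psi'$ is unbounded if $u_*<\infty$.

\textup{(b)} Let $\psi_{0,n}\to\psi_0$ in $X$ and $u_1<u_*(\psi_0)$. Then $u_*(\psi_{0,n})>u_1$ for large $n$. On $[0,u_1]\times[0,\infty)$ we have $(1+r)(\psi_n'-\psi')\to0$ and $\mu_n\to\mu$ uniformly.
\end{lem}

\begin{proof}
(a) By~\eqref{Nlow}, $N$ is bounded below for $r\ge1$. There $\kappa\le M(0)/r$ and $|\theta|\le C\|\psi(u)\|_X/r$, so~\eqref{K} yields $|D\psi'|\le Cr^{-4}\|\psi(u)\|_X$. Integrate along rays and apply Gronwall's inequality.

(b) Let $A=1+\sup_{u\le u_1}|\psi'|$. Consider the maximal subinterval $[0,u_n]$ of $[0,u_1]$ on which $|\psi_n'|\le A$. By (a), the solutions are bounded in $X$ there, uniformly in $n$. Hence $|\theta_n|+|\sigma_n-h_n|\le Cr(1+r)^{-2}$. With $\delta(u)=\sup_r(1+r)^2|\psi_n-\psi|$, the formulas~\eqref{eq} give
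\[
|\theta_n-\theta|+|\sigma_n-\sigma|+|h_n-h|\le\frac{C\delta}{1+r},\qquad |D(\psi_n-\psi)|\le\frac{C\delta}{(1+r)^2}.
\]
So $\delta\to0$ uniformly, and the rays and the mass ratios converge. The coefficient and the source term in~\eqref{raypsi} converge uniformly too, because they are $O(r)$ near the center, uniformly in $n$. Integrating~\eqref{raypsi}, and using the $X$ bound for large $r$, we get $(1+r)(\psi_n'-\psi')\to0$ uniformly. Therefore $u_n=u_1$ for large $n$.
\end{proof}

We can now describe a breakdown in finite time. The last assertion in (N) is a version of the extension principle in~\cite{Chr93}.

\begin{lem}\label{naked}
There is an absolute constant $c_0>0$ such that \textup{(N)} holds whenever $u_*<\infty$.
\end{lem}

\begin{proof}
Fix $r_1>0$. On $\{r\ge r_1\}$, the function $N$ is bounded below by~\eqref{Nlow}, and then so is $\sigma$ by~\eqref{cone}. There~\eqref{K} gives $|D\psi'|\le C(1+\sup_{r\ge r_1}|\psi'(u,r)|)$. Hence $\psi'$ is bounded on $\{r\ge r_1\}$.

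Now suppose that $\mu\le c_0\le\frac12$ on $[u_1,u_*)\times(0,2r_1]$ for some $u_1<u_*$ and $r_1>0$. For $u_2\in(u_1,u_*)$, let $W$ be the supremum of $r^{1/2}|\psi'|$ over $[u_1,u_2]\times(0,2r_1]$. For $r\le r_1$ we have $\kappa\le c_0$ and $|\theta|+rS\le2Wr^{1/2}$. Therefore
\[
\Big|\frac d{dr}\psi'\Big|\le C\kappa Wr^{-3/2}\le Cc_0Wr^{-3/2}.
\]
Rays enter this region through $u=u_1$ or $r=r_1$, where $\psi'$ is bounded. It follows that $W\le A+Cc_0W$, with $A$ independent of $u_2$ and $C$ absolute. If $c_0$ is small, $W$ is thus bounded as $u_2\to u_*$. Then $\theta=O(r^{1/2})$ and $\kappa=O(r)$, so $\frac d{dr}\psi'=O(r^{-1/2})$. Hence $\psi'$ is bounded, which contradicts Lemma~\ref{local}(a).
\end{proof}

\section{Weak fields and strong fields}

This section treats the two extreme regimes, to which the general case will be reduced. The first lemma is a small data result in the spirit of~\cite{Chr86,LOY}. Its hypothesis is scale invariant and does not require the total variation of $\psi$ to be small.

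\begin{lem}\label{weak}
There is an absolute constant $\eps_1>0$ with the following property. If $\sup_r r|\psi'(u_1,r)|\le\eps_1$ for some $u_1<u_*$, then \textup{(D)} holds.
\end{lem}

\begin{proof}
We may take $u_1=0$. Let $v=v(u,r)\ge r$ be the radius at time $0$ of the ray through $(u,r)$.

\emph{Step 1: smallness persists.} Let $B$ be the supremum of $r|\psi'|$ up to a given time. Then $|\theta|\le B$ and $\mu,\kappa\le B^2$ by~\eqref{cone}. As long as $B\le2\eps_1$, integration of~\eqref{K} gives
\[
|\psi'(u,r)|\le\frac{\eps_1}{v}+CB^3\Big(\frac1r-\frac1v\Big)\le\frac{\eps_1}{r}.
\]
By continuity, $B\le\eps_1$ at all times.

\emph{Step 2: a weighted bound.} Since $rh'/h=\mu/N\le1$, the function $h/r$ is nonincreasing in $r$. So the ratio of the radius of an outer ray to that of an inner ray is nondecreasing in time. This means that $v(u,s)\ge(s/r)\,v(u,r)$ for $s\le r$. The weight $w=r^{1/2}(1+v)^{5/4}$ is thus increasing in $r$, and $w(u,s)\ge(s/r)^{7/4}w(u,r)$ for $s\le r$.

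Let $Z$ be the supremum of $w|\psi'|$ up to a given time $u<u_*$. It is finite, and we call its initial value $Z_0$. From $Q'=r\psi'$ we get $|\theta|\le4rZ/w$, and clearly $S\le Z/w$. Hence
\begin{equation}\label{wK}
\Big|\frac d{dr}\psi'\Big|\le C\kappa Z\,r^{-3/2}(1+v)^{-5/4}.
\end{equation}
As $v$ is constant on rays and $\kappa\le\eps_1^2$, integration gives $Z\le Z_0+C\eps_1^2Z$. So $Z\le2Z_0$ if $\eps_1$ is small.

\emph{Step 3: decay.} From now on constants may depend on the solution. We have shown that $\theta^2\le Cr(1+v)^{-5/2}$. So $\sigma$ and $h$ are bounded below, and $u$ is comparable to $v-r$. By~\eqref{cone},
\[
m(u,r)\le C\int_0^r\frac{s\,ds}{(1+u+s)^{5/2}}\le\frac{Cr^2}{(1+u)^{1/2}(1+u+r)^2}.
\]
Inserting this in~\eqref{wK} gives $|\frac d{dr}\psi'|\le Cr^{-1/2}(v-r)^{-1/2}(1+v)^{-13/4}$. Consequently $|\psi'|\le C(1+u+r)^{-3}$. Lemma~\ref{local}(a) now shows that $u_*=\infty$, and the bound on $m$ shows that $M(u)\to0$.
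\end{proof}

The second lemma says that a single sphere with $\mu$ close to $1$ rules out dispersion. Its proof adapts the comparison between two rays from~\cite{Chr91}. We fix
\[
\nu=e^{-40}/100 .
\]

\begin{lem}\label{strong}
Suppose that $N(u_0,r_0)\le\nu$. Then $r\ge0.9\,r_0$ and $2m\ge0.9\,r_0$ on the ray from $(u_0,r_0)$, for all $u\in[u_0,u_*)$. If $u_*=\infty$, then \textup{(B)} holds.
\end{lem}

\begin{proof}
By scaling we take $r_0=1$. Let $r_1(u)$ and $r_2(u)$ be the rays from $(u_0,0.9)$ and $(u_0,1)$. Subscripts will denote values on these rays. We work on the maximal time interval on which $r_2\ge0.95$. Since $h$ is nondecreasing in $r$, there we have $0.05\le r_2-r_1\le0.1$, and so $r_1\ge0.85$.

Let $x=r_2-2m_2>0$. The definition of $h$ gives
\[
\sigma_2x=r_2h_2=\int_0^{r_2}\sigma\,dr\ \ge\ \frac{\sigma_1}{20}.
\]
Next, $h\theta^2=2\sigma m'$ and $2m_2\le1$. So by Cauchy--Schwarz,
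\[
(\xi_2-\xi_1)^2\le\frac14\int_{r_1}^{r_2}h\theta^2\,dr\int_{r_1}^{r_2}\frac{h}{r^2}\,dr\le\frac{\sigma_2h_2}{16}.
\]
Combining these bounds with~\eqref{ray}, we obtain
\[
\frac{dx}{du}=-\frac{h_2}2+\frac{2\xi_2^2}{\sigma_2}\ \le\ -\frac{h_2}4+\frac{4\xi_1^2}{\sigma_2}\ \le\ -\frac{h_2}4+80\,x\,\frac{\xi_1^2}{\sigma_1}.
\]
Also by~\eqref{ray}, $\int\xi_1^2/\sigma_1\,du\le m_1(u_0)\le\frac12$. Gronwall's inequality yields
\[
x(u)+\frac14\int_{u_0}^uh_2\,du'\le e^{40}x(u_0)\le0.01 .
\]
Thus $r_2\ge0.98$ and $2m_2\ge0.97$, and the time interval is all of $[u_0,u_*)$. Finally, the proper time of the center is $\int\sigma(u,0)\,du$. It is finite because $\sigma(u,0)\le h_2$.
\end{proof}

\section{General data}

We now consider solutions with $N\ge\nu$, and show that they enter the weak field regime within a definite time if they exist that long. Given $\eps>0$, we say that the cone $u$ is \emph{quiet beyond $R$} if
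\[
m(u,2R)\le\eps R\qquad\text{and}\qquad r|\psi'(u,r)|\le\eps\quad\text{for all }r\ge R .
\]
Apart from the mass bound, nothing is assumed for $r<R$. In particular the field may be strong at scales $r\lesssim\eps R$.

\begin{prop}\label{core}
The following holds whenever $\eps$ is smaller than an absolute constant. Let the cone $u_0$ be quiet beyond $R$, and let $r=\gamma(u)$ be the ray from $(u_0,4R)$. Let $u_1\in(u_0,u_*)$ be such that $\gamma(u_1)\ge R$ and $N\ge\nu$ for $u_0\le u\le u_1$. Then:
\begin{itemize}
\item[(a)] for each $u\in[u_0,u_1]$, the function $r^{-1/2}h(u,r)$ is nonincreasing on $[R,\infty)$;
\item[(b)] if $\gamma(u_1)=R$, then some cone $u\in[u_0,u_1]$ is quiet beyond $R/2$.
\end{itemize}
\end{prop}

\subsection{Fields which do not radiate}

We first prove the rigidity statement that corresponds to~\eqref{channel}. Its first hypothesis expresses the absence of incoming radiation, and its second the absence of outgoing radiation. The third removes the Coulomb direction $P(R)$.

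\begin{lem}\label{rigid}
Let $h$, $h'$ and $Q$ be continuous on $\R\times[1,\infty)$, with $C^{-1}\le h\le1$, $0\le h'\le Cr^{-2}$ and $h(u,\infty)=1$. Set $\theta=Q/r$, and assume that:
\begin{itemize}
\item[(i)] $|Q|\le C$, and $|Q(u,s)-Q(u,r)|\le Cr^{-1/2}$ for $s\ge r$;
\item[(ii)] $D\theta=\frac12h'\theta-\xi/r$ along every ray, where now $\xi=-\frac12\int_r^\infty h\theta\,\frac{ds}s$;
\item[(iii)] $F=\frac12hQ-r\xi$ satisfies $\sup_{T>0}\big|\int_0^TF(u,K)\,du\big|<\infty$ for every $K\ge1$.
\end{itemize}
Then $Q\equiv0$.
\end{lem}

\begin{proof}
By (i), $Q(u,r)=q(u)+O(r^{-1/2})$ for some bounded function $q$. By (ii), $DQ=O(1/r)$. Following rays of larger and larger radius over a fixed time interval, we see that $q$ is constant. Since $h=1+O(1/r)$, it follows that $F=q+O(r^{-1/2})$ uniformly in $u$. Averaging in time and using (iii) gives $q=0$.

Therefore $\Theta(r):=\sup_u|\theta(u,r)|\le Cr^{-3/2}$. Every ray tends to $r=\infty$ in the past, and along it $\frac{d\theta}{dr}=-\frac{h'}h\theta+\frac{2\xi}{rh}$. Integrating from infinity,
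\begin{equation}\label{volterra}
\Theta(r)\le\int_r^\infty\Big(\frac{C}{s^2}\,\Theta(s)+\frac{1+C/s}{s}\int_s^\infty\Theta(t)\,\frac{dt}t\Big)ds .
\end{equation}
For $B=\sup_{r\ge K}r^{3/2}\Theta(r)$ this gives $B\le(\frac49+\frac CK)B$. Hence $\Theta=0$ on $[K,\infty)$ when $K$ is large. Gronwall's inequality applied to~\eqref{volterra} then shows that $\Theta=0$ on $[1,K]$.
\end{proof}

\subsection{Proof of Proposition~\ref{core}}

By scaling and translation we take $R=1$ and $u_0=0$. We work in $0\le u\le u_1$. As before, $v=v(u,r)$ is the initial radius of the ray through $(u,r)$. All constants in this proof are absolute, since $\nu$ is.

\smallskip
\emph{Step 1: the mass.} On the initial cone $\int_1^2\theta^2\,dr\le C\eps$, and $|Q'|\le\eps$ for $r\ge1$. Hence $|Q|\le C\eps^{1/2}+\eps r$ for $r\ge1$, and $m(0,r)\le C\eps(1+\eps r)$ for all $r$. Since $m$ is nonincreasing along rays,
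\[
m(u,r)\le C\eps(1+\eps v).
\]
Suppose that, up to some time, $\mu\le\frac13$ for $r\ge1$. Then $rh'/h=\mu/N\le\frac12$ there, so $r^{-1/2}h$ is nonincreasing on $[1,\infty)$. Along a ray outside $\gamma$, the quantity $\sqrt r$ therefore decreases no faster than $\sqrt\gamma$. This gives $\sqrt v-\sqrt r\le1$ outside $\gamma$, and so $v\le4\max(1,r)$ everywhere. It follows that
\begin{equation}\label{mass}
m(u,r)\le C\eps(1+\eps r),\qquad \kappa(u,r)\le C\Big(\frac\eps r+\eps^2\Big).
\end{equation}
In particular $\mu\le C\eps$ for $r\ge1$. By continuity, \eqref{mass} holds up to time $u_1$. This proves (a).

\smallskip
\emph{Step 2: the incoming radiation.} Let $\Omega=\{v\ge1\}$. If a point lies in $\Omega$, then so do its past ray and all points of its cone with larger radius. By~\eqref{K},
\begin{equation}\label{K2}
\Big|\frac d{dr}\psi'\Big|\le C\Big(\frac{\kappa S}{r}+\frac{\kappa^{3/2}}{r^2}\Big).
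\end{equation}
Let $B<\infty$ be the supremum of $r|\psi'|$ over $\Omega\cap\{r\ge\frac12\}$. On this set $\kappa\le C\eps$, so
\[
|\psi'(u,r)|\le\frac\eps v+C\big(\eps B+\eps^{3/2}\big)\Big(\frac1r-\frac1v\Big).
\]
Thus $B\le\max\{\eps,\,C(\eps B+\eps^{3/2})\}$. For small $\eps$ this means
\begin{equation}\label{far}
r|\psi'|\le\eps\qquad\text{on }\Omega\cap\{r\ge\tfrac12\}.
\end{equation}
Next let $Z(r)$ be the supremum of $|\psi'|$ over the points of $\Omega$ with radius at least $r$. For $\eps\le r\le1$, \eqref{mass}--\eqref{far} give
\[
Z(r)\le\eps+C\int_r^1\Big(\frac{\eps Z(s)}{s^2}+\frac{\eps^{3/2}}{s^{7/2}}\Big)ds .
\]
Since $\int_\eps^1\eps s^{-2}ds\le1$, Gronwall's inequality yields
\begin{equation}\label{near}
|\psi'|\le C\big(\eps+\eps^{3/2}r^{-5/2}\big)\qquad\text{on }\Omega\cap\{r\ge\eps\}.
\end{equation}

\smallskip
\emph{Step 3: the uncontrolled rays leave.} Assume from now on that $\gamma(u_1)=1$. We change the time variable so that $\sigma=1$ on $\gamma$. Then $h=1-O(\eps)$ on $\gamma$. Hence $\gamma(u)=4-u/2+O(\eps)$ and $u_1\ge6$. For $\eps\le r\le\gamma(u)$, \eqref{cone} and~\eqref{mass} give
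\[
\log\frac1\sigma\le\frac1r\int_r^{\gamma}\theta^2\,ds\le\frac{C\eps}r,\qquad N\ge\max\Big(\nu,\,1-\frac{C\eps}r\Big).
\]
So $1/h\le1+C\eps/r$ there. The ray $v=1$ thus reaches the radius $\eps$ by the time $2+C\eps\log(1/\eps)<3$. Consequently $\Omega$ contains $[3,5]\times[\eps,\infty)$.

For $3\le u\le5$ we have $1\le\gamma(u)\le3$. At these times, \eqref{K} and~\eqref{near} give $|\theta(u,\eps)|\le C$. Integrating $Q'=r\psi'$, we obtain
\begin{equation}\label{Qbound}
|Q|\le C\eps,\qquad |Q'|\le C\big(\eps r+\eps^{3/2}r^{-3/2}\big)\qquad\text{for }3\le u\le5,\quad\eps\le r\le\gamma(u).
\end{equation}

\smallskip
\emph{Step 4: the mass is radiated.} Suppose that (b) fails for a sequence of solutions with $\eps=\eps_n\to0$. We drop the index $n$ where possible. By~\eqref{far}, the second condition for being quiet beyond $\frac12$ holds on each cone $u\in[3,5]$. So the first condition fails, and $m(u,\gamma(u))\ge m(u,1)>\eps/2$ for all these $u$.

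We now divide $u$, $r$, $m$ and $Q$ by $\eps$. This produces a time interval of length $2/\eps$ on which $1/\eps\le\gamma\le3/\eps$ and
\begin{equation}\label{rescaled}
|Q|\le C,\qquad |Q'|\le C\big(\eps^2r+r^{-3/2}\big)\qquad\text{for }1\le r\le\gamma(u).
\end{equation}
Let $M_n(u)$ and $\Xi_n(u)$ be the values of $m$ and $\xi$ on $\gamma$. Then $\frac12\le M_n\le C$ and $\frac d{du}M_n=-\Xi_n^2$. Divide the time interval into pieces of length $\eps^{-1/2}$. On one of them $\int\Xi_n^2\,du\le C\eps^{1/2}$, and we translate its midpoint to $u=0$. Along a subsequence, $M_n$ then tends to a constant $M_\infty\ge\frac12$, uniformly on compact time intervals.

For $1\le r\le\gamma$, the definition of $\xi$ and~\eqref{cone} give
\begin{equation}\label{three}
\xi=\Xi_n-\int_r^\gamma\frac{hQ}{2s^2}\,ds,\qquad
\sigma=\exp\Big(-\int_r^\gamma\frac{Q^2}{s^3}\,ds\Big),\qquad
\sigma m=M_n-\int_r^\gamma\frac{\sigma Q^2}{2s^2}\,ds .
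\end{equation}
By \eqref{ray}, \eqref{rescaled} and~\eqref{three}, we have $|\p_uQ|\le C+|\Xi_n|$. So the functions $Q$ are bounded and equicontinuous. Passing to a further subsequence, they converge locally uniformly on $\R\times[1,\infty)$. By~\eqref{three} and dominated convergence, so do $\sigma$, $m$, $h$, $h'$ and $\xi-\Xi_n$. Hence the rays converge as well.

We check that the limit satisfies the hypotheses of Lemma~\ref{rigid}. The conditions on $h$ follow from~\eqref{three}, $m\le C$ and $N\ge\nu$. Condition (i) follows from~\eqref{rescaled}. Condition (ii) follows from the integrated form of~\eqref{ray}, because $\Xi_n\to0$ in $L^2_{\mathrm{loc}}$. For (iii), note that $F$ vanishes at the center for each solution of the sequence. So~\eqref{charge} gives
\[
\int_0^TF(u,K)\,du=\Big[\int_0^KQ\,dr\Big]_{u=0}^{u=T}.
\]
Moreover, $N\ge\nu$ and $m\le C$ imply
\[
\Big|\int_0^KQ\,dr\Big|\le K^{3/2}\Big(\int_0^K\theta^2\,dr\Big)^{1/2}\le CK^{3/2}.
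\]
The resulting bound on $\int_0^TF(u,K)\,du$ is independent of $T$ and passes to the limit.

Hence $Q\equiv0$ in the limit. By~\eqref{three}, the limiting mass equals $M_\infty\ge\frac12$ on all of $\R\times[1,\infty)$. Then $N\le0$ at $r=1$, which contradicts $N\ge\nu$. This proves (b). \qed

\subsection{Proof of Theorem~\ref{T1}}

Fix $\eps\le\min(\eps_1,\frac1{100})$ for which Proposition~\ref{core} holds. Let $R_0$ satisfy~\eqref{R0}; every sufficiently large radius does. We prove the last assertion of the theorem first. If (D) holds, then $N>\nu$ everywhere by Lemma~\ref{strong}.

Conversely, assume that $u_*>41R_0$ and that $N\ge\nu$ for $u\le41R_0$. Since $m\le\eps R_0$, \eqref{cone} shows that $h(u,R_0)\ge\frac12$ at all times. Let $R_j=2^{-j}R_0$. We construct times $0=u_0\le u_1\le\cdots$ such that the cone $u_j$ is quiet beyond $R_j$ and
\[
u_{j+1}-u_j\le12\cdot2^{-j/2}R_0 .
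\]
The sum of the right-hand sides is less than $41R_0$.

The cone $u_0$ is quiet beyond $R_0$ by~\eqref{R0}. Given $u_j$, let $\gamma$ be the ray from $(u_j,4R_j)$. As long as $\gamma\ge R_j$ and $u\le41R_0$, Proposition~\ref{core}(a) gives
\[
h(u,\gamma(u))\ge h(u,R_j)\ge2^{-j/2}h(u,R_0)\ge\tfrac12\,2^{-j/2}.
\]
So $\gamma$ reaches $R_j$ within the time $12\cdot2^{-j/2}R_0$, and Proposition~\ref{core}(b) provides $u_{j+1}$.

The times $u_j$ increase to a limit $u_\infty<41R_0<u_*$. Since $\psi'$ is continuous, $r|\psi'(u_\infty,r)|\le\eps$ for every $r>0$. Lemma~\ref{weak} now gives (D).

The three alternatives are clearly exclusive. If $u_*<\infty$, then (N) holds by Lemma~\ref{naked}. If $u_*=\infty$ and $N\le\nu$ at some point, then (B) holds by Lemma~\ref{strong}. In the remaining case we have just proved (D). \qed

\subsection{Proof of Theorem~\ref{T2}}

Let $\psi_0\in\calD$. Then $\sup_rr|\psi'(u_1,r)|\le\eps_1/2$ for some large $u_1$. By Lemma~\ref{local}(b), the solutions with nearby data exist past $u_1$ and satisfy the hypothesis of Lemma~\ref{weak}. So $\calD$ is open.

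Let $\psi_0\in\p\calD$. Dispersive solutions satisfy $N>\nu$, so Lemma~\ref{local}(b) shows that the solution with datum $\psi_0$ has $N\ge\nu$ everywhere. As $\psi_0\notin\calD$, Theorem~\ref{T1} forces $u_*\le41R_0$, and (N) holds.

Finally, let $\psi_0\ne0$, and let $\theta_0$ be the corresponding function $\theta$. Then $\theta_0(r_0)\ne0$ for some $r_0>0$, since otherwise $\phi(0,\cdot)$ would be constant and hence zero. For the datum $a\psi_0$ we have
\[
N(0,r_0)=\frac1{r_0}\int_0^{r_0}\exp\Big(-a^2\int_s^{r_0}\theta_0^2(t)\,\frac{dt}t\Big)ds\longrightarrow0\qquad\text{as }a\to\infty .
\]
By Lemma~\ref{strong}, $a\psi_0\notin\calD$ for large $a$. Since $\calD$ is open and contains $0$, the number $a_*=\inf\{a>0\mid a\psi_0\notin\calD\}$ is positive and finite, and $a_*\psi_0\in\p\calD$. \qed

\end{document}
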